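\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title[The moduli part over an arbitrary base]{On the moduli part of log Calabi--Yau families over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\src}{\operatorname{src}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}

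\begin{document}

\begin{abstract}
We prove that the moduli part, that is, the Hodge line bundle, of a family of semi-log canonical Calabi--Yau pairs is semi-ample over every base of finite type over $\C$. The base may be non-normal, non-reduced, non-proper, or an Artin stack. This removes the normality assumption from the abundance theorem of Ambro and Fujino--Gongyo and from the b-semi-ampleness theorem of Bakker--Filipazzi--Mauri--Tsimerman. As an application, we construct compactifications of Baily--Borel type without normalizing the moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our goal is the theorem below. In it, the \emph{source} of a semi-log canonical (slc) Calabi--Yau pair is the crepant birational class of a minimal log canonical center on a dlt model (see \ref{sources}).

\begin{thm}[{cf.~\cite[Theorem 1.1]{FG1} and \cite[Theorem 1.5]{BFMT}}]\label{main}
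Let $\cY$ be a quasi-separated algebraic stack of finite type over $\C$, for example an arbitrary scheme of finite type. Let $f:(X,B)\to\cY$ be a Calabi--Yau family with Hodge line bundle $L$. Then $L$ is semi-ample.

More precisely, there is a morphism $\varphi:\cY\to\PP^N$ with $\varphi^*\cO(1)\simeq L^k$ for some $k>0$, which has the following properties.
\begin{itemize}
\item[(1)] The source of $(X_y,B_y)$ is constant on each connected component of each fiber of $\varphi$. The points with a given source have finite image under $\varphi$.
\item[(2)] Let $V$ be a normal variety carrying a Calabi--Yau family which, over a dense open set $V^\circ$, is induced by a morphism $V^\circ\to\cY$. Then $V^\circ\to\PP^N$ extends to $V$, and the pull-back of $\cO(1)$ is the $k$-th power of the Hodge line bundle of $V$.
\end{itemize}
\end{thm}

We use the following weak notion of a family.

\begin{defn}[Calabi--Yau families]\label{def-family}
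Let $Y$ be a scheme of finite type over $\C$ and let $r$ be a positive even integer. A \emph{Calabi--Yau family} over $Y$ consists of a flat projective morphism $f:X\to Y$ with connected fibers, an effective $\Q$-divisor $B$ on $X_0=X\times_YY_{\red}$, a line bundle $L$ on $Y$, and an isomorphism
$$
\theta:f^*L|_U\longrightarrow\omega_{U/Y}^{\otimes r},
$$
where $U$ is the complement of $\Supp B$ in the Gorenstein locus of $f$. We require that
\begin{itemize}
\item[(1)] $rB$ is a relative Mumford divisor and $(X_0,B)\to Y_{\red}$ is locally stable in the sense of \cite{Ko2}, so that the fibers are slc pairs;
\item[(2)] on $X_0$, the map $\theta$ extends to $f^*L|_{X_0}\simeq\omega^{[r]}_{X_0/Y_{\red}}(rB)$.
\end{itemize}
We call $L$ the \emph{Hodge line bundle}. A Calabi--Yau family over a stack is one over a smooth atlas together with a descent datum. No polarization is required to descend.
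\end{defn}

For reduced $Y$, this is a locally stable family with $r(K_{X/Y}+B)\sim f^*L$. For non-reduced $Y$, we impose no flatness condition on $B$. In particular, K-flat families whose $r$-th log canonical sheaf comes from the base are included. Replacing $r$ with a multiple replaces $L$ with a power, and we do this freely.

Let us compare Theorem \ref{main} with earlier work. Let $f:(X,B)\to Y$ be a fibration of normal projective varieties such that $(X,B)$ is log canonical and $K_X+B\sim_{\Q,Y}0$. Over a dense open set, $f$ is a Calabi--Yau family. This family extends over an alteration of $Y$, and there the moduli $\Q$-b-divisor $\mathbf M$ is the closure of $\frac1rL$. Ambro \cite{A2} in the klt case, and Fujino and Gongyo \cite{FG1} in general, showed that $\mathbf M$ is b-nef and abundant. Bakker, Filipazzi, Mauri, and Tsimerman \cite{BFMT} showed that it is b-semi-ample, and Hu, Liu, and Shen \cite{HLS} gave another proof.

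These theorems only concern the normalization of the base, whereas moduli spaces of slc pairs are usually not normal. In characteristic zero, semi-ampleness does not descend from the normalization, or even from the reduction (see \cite[Section 3]{Ke}). The Griffiths bundle of a variation of Hodge structure is treated on non-normal spaces in \cite{BBT} and \cite{BFMT}. For the Hodge bundle, \cite[Theorem 1.7]{BFMT} assumes that the base is a normal separated Deligne--Mumford stack. Results on non-normal moduli spaces of boundary polarized surface pairs are in \cite{ABB} and \cite{BL}. Theorem \ref{main} yields compactifications in any dimension without normalization.

\begin{cor}\label{cor}
In Theorem \ref{main}, let $\pi:\cY\to M$ be a coarse or good moduli space, with $M$ separated and of finite type. Assume that $\pi$ contracts every curve along which the source is constant. Then $M$ is a schematically dense open subscheme of a projective scheme $\overline M$, and a power of $L$ is the pull-back of an ample line bundle on $\overline M$. For $V$ as in Theorem \ref{main} {\em(2)}, the morphism $V^\circ\to M$ extends to $V\to\overline M$.
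\end{cor}

Here is the idea of the proof of Theorem \ref{main}. Suppose first that the base $Y$ is projective, and let $F\subset Y$ be a maximal connected set on which $L$ is numerically trivial. The main point is to trivialize a power of $L$ on an analytic neighborhood of $F$, nilpotents included. We single out a \emph{canonical cycle} on a cyclic cover of each slc fiber, by means of Deligne's splitting of a mixed Hodge structure. Integration over it gives a germ of a section of $L^{-1}$ on $Y$ itself, however singular $Y$ is. We show that these germs patch along $F$. We also show that two families which agree over a schematically dense open set have the same germs, even at points where their fibers differ. The second fact allows us to compactify a presentation of a stack and to encode it in one non-normal projective scheme.

Several ingredients come from elsewhere. The case of a normal base, \cite[Theorem 1.5]{BFMT}, is an input to our proof. The passage to minimal log canonical centers is due to Fujino and Gongyo \cite{FG1}. Sources and the finiteness of B-representations are used to prove that $L|_F$ is torsion in \cite{BFMT}. Koll\'ar's gluing relations were applied to the moduli part by Floris \cite{Fl}. On log smooth bases, trivializations near $F$ go back to Green, Griffiths, and Robles and are central in \cite{BFMT} and \cite{HLS}. The criterion in Section \ref{sec-criterion} is essentially a special case of \cite[Theorem 1.4]{HLS}, and we include a proof of the case we need.

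Our exponent $k$ depends on the family. We do not prove the effective b-semi-ampleness conjecture \cite[Conjecture 7.13.3]{PS}. See Remark \ref{final}.

All schemes are of finite type over $\C$ unless otherwise stated, and points are closed points. The normalization of a scheme means that of its reduction. For singularities of pairs we follow \cite{Ko1}, and for b-divisors we follow \cite{FG1}.

\section{Preliminaries}

\begin{say}[Locally stable families]\label{loc-stable}
We use the following facts from \cite[Chapters 2 and 4]{Ko2}. Local stability is preserved by base change between reduced schemes, so Calabi--Yau families can be pulled back along any morphism. In a proper family of pairs whose relative log canonical divisor is $\Q$-Cartier, the slc fibers form an open set. Finally, let $f:(X,B)\to Y$ be locally stable with $Y$ smooth, and let $(X_1,B_1)$ be a component of the normalization, the conductor being included in $B_1$. Then, for every smooth divisor $P\subset Y$, the divisor $f^*P$ on $X_1$ is reduced and $(X_1,B_1+f^*P)$ is log canonical.
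\end{say}

\begin{thm}[{\cite[Theorem 1.5]{BFMT}}]\label{bfmt}
The moduli $\Q$-b-divisor of a projective lc-trivial fibration whose boundary is effective over the generic point of the base is b-semi-ample.
\end{thm}

\begin{say}[Normal bases]\label{normal}
The Hodge line bundle of a Calabi--Yau family over a normal projective variety $Y$ is semi-ample. Indeed, by Stein factorization and norms, we may check this after an alteration. So we may assume that $Y$ is smooth and that $X_1\to Y$ has connected fibers. By \ref{loc-stable}, the discriminant of $(X_1,B_1)\to Y$ vanishes on every smooth model of $Y$. Hence $r\mathbf M\sim_\Q\overline L$, and Theorem \ref{bfmt} applies.
\end{say}

We need two elementary lemmas.

\begin{lem}\label{adjoin}
Let $j:Y^\circ\to Y$ be an open subscheme of a projective scheme, let $N$ be a line bundle on $Y$, and let $u_1,\dots,u_l\in H^0(Y^\circ,N)$. Assume that, on the normalization of the closure of $Y^\circ$, the $u_i$ extend to sections without common zeros. Then there is a finite morphism $\pi:Y'\to Y$, which is an isomorphism over $Y^\circ$, such that $Y^\circ$ is schematically dense in $Y'$ and the $u_i$ extend to sections generating $\pi^*N$.
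\end{lem}

\begin{proof}
Let $e$ be a local generator of $N$. Some monic polynomial in $u_i/e$ with coefficients in $\cO_Y$ vanishes on $Y^\circ_{\red}$, so a power of it vanishes on $Y^\circ$. Thus the $u_i/e$ generate a finite $\cO_Y$-subalgebra of $j_*\cO_{Y^\circ}$, which does not depend on $e$. Let $Y'$ be its spectrum. Its normalization is that of the closure of $Y^\circ$, so the $u_i$ have no common zeros on $Y'$.
\end{proof}

\begin{lem}\label{curves}
Let $V$ be a scheme, $V^\circ\subset V$ a Zariski open set, $\mathcal G$ an algebraically constructible sheaf on $V^\circ$, and $N$ an analytic neighborhood of $v\in V$. Let elements $\gamma_x\in\mathcal G_x$ be given for $x\in N\cap V^\circ$. Assume that, for every morphism $(C,c)\to(V,v)$ from a smooth irreducible pointed curve whose image meets $V^\circ$, they form a section of the pull-back of $\mathcal G$ which vanishes on a punctured neighborhood of $c$. Then $\gamma_x=0$ for all $x\in V^\circ$ near $v$.
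\end{lem}

\begin{proof}
Stratify $V^\circ$ so that $\mathcal G$ is locally constant on each stratum. Let $\Sigma$ be an irreducible stratum and let $p:\Sigma'\to\overline\Sigma$ be a resolution. Let $w\in p^{-1}(v)$. Take algebraic \'etale coordinates at $w$ and a small coordinate ball mapping into $N$. Any point $x$ of the ball lies on a linear disc through $w$, and this disc is an open piece of a smooth algebraic curve. If $p(x)\in\Sigma$, then the part of the disc lying over $\Sigma$ is the complement of a finite set, and so it is connected. On this part, $\gamma$ is a section of a local system vanishing near $w$. Hence $\gamma_{p(x)}=0$. We conclude by the properness of $p$.
\end{proof}

\section{A short review of sources}

This section collects what we need about sources. The results are largely known to experts (see \cite{FG1}, \cite{ABB}, and \cite{BFMT}), but we have to keep track of pluricanonical forms.

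\begin{say}[Marked sources]\label{sources}
A \emph{marked pair} $(S,\Delta,\omega)$ is a projective klt pair with a rational $r$-canonical form $\omega$ whose divisor is $-r\Delta$. Two marked pairs are \emph{equivalent} if a birational map identifies the forms. We use the following facts.
\begin{itemize}
\item[(a)] Let $(V,\Delta)$ be a dlt pair which is projective with connected fibers over a point or over a germ $(C,c)$ of a smooth curve. In the second case, assume that some log canonical center lies over $c$. Let $\omega$ be an $r$-canonical form with divisor $-r\Delta$. Then all minimal log canonical centers lie over the closed point (we take $V$ itself if the pair is klt). With the iterated residues of $\omega$, they are equivalent marked pairs. Their class does not change if $V$ is replaced with another such birational model with the same form $\omega$. See \cite[Theorems 4.40 and 4.45]{Ko1} and \cite[Lemma 4.9]{Fu}.
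\item[(b)] The numbers $a\in\C^*$ for which $(S,\Delta,a\omega)$ is equivalent to $(S,\Delta,\omega)$ form a finite group \cite[Theorem 1.1]{FG2}.
\end{itemize}
Consider a connected projective slc pair with a generator of its $r$-th log canonical sheaf. We apply (a) to a dlt blow-up of a component of the normalization. The result does not depend on the component. Indeed, the pair is connected in codimension one, and the two residues along a double divisor agree because $r$ is even.

For a Calabi--Yau family over $Y$, let $\widehat Y$ be the total space of $L$ minus the zero section. For $(y,e)\in\widehat Y$, the form $\theta(e)$ on $X_y$ thus determines a class $\src(y,e)$, the \emph{marked source}. The underlying crepant birational class of pairs is the \emph{source} $\src(y)$.
\end{say}

\begin{say}[Families over curves]\label{over-curves}
Consider a Calabi--Yau family over a smooth curve $C$. After a finite base change, we may assume that a component $X_1$ of the normalization has connected fibers and that the source of the geometric generic fiber is defined over $\C(C)$. Let $c\in C$, let $t$ be a local parameter, and let $e$ be a local generator of $L$.

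We call a rational $r$-canonical form on a variety over $C$ \emph{tight at $c$} if it has a pole of order at most $r$ along every divisor over $c$ on every birational model, with equality for some divisor. If $\omega$ and $u\omega$ are both tight at $c$, where $u\in\C(C)$, then $u$ is a unit at $c$.

Near the fiber over $c$, the form $\omega=\theta(e)\otimes(dt/t)^{r}$ has divisor $-r(B_1+X_{1,c})$. By \ref{loc-stable}, it is tight. Let $(V,\Delta)$ be a dlt blow-up of $(X_1,B_1+X_{1,c})$. Adjunction to the strict transform of a component of $X_c$ shows that the class attached to $(V,\Delta,\omega)$ by \ref{sources} (a) is $\src(c,e(c))$.

Let $S'\subset V$ be minimal among the log canonical centers dominating $C$, or $S'=V$ if there are none. Define $(S',\Delta',\omega')$ by adjunction. By \ref{sources} (a), $S'$ contains a minimal log canonical center lying over $c$. Hence $\omega'$ is tight at $c$, and $(S',\Delta',\omega')$ also computes $\src(c,e(c))$. Tightness means that the discriminant of the klt-trivial fibration $(S',\Delta'-S'_c)\to C$ vanishes at $c$. This holds for every $c$. So, if $C$ is projective, the moduli divisor of the source of the generic fiber is $\Q$-linearly equivalent to $\frac1rL$. This is the comparison proved in \cite[Section 4]{FG1}.
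\end{say}

\begin{lem}\label{two-ext}
Suppose that two Calabi--Yau families over a normal variety are isomorphic over a dense open set. Then the isomorphism of their Hodge line bundles extends to the whole variety, and the extension preserves marked sources.
\end{lem}

\begin{proof}
Both assertions can be checked on smooth curves meeting the open set, and after a finite base change. By \ref{over-curves}, a rational section $e$ of $L$ is a generator at $c$ if and only if $\theta(e)\otimes(dt/t)^r$ is tight at $c$. This condition only depends on the generic fiber. The second assertion follows from \ref{over-curves} and the birational invariance in \ref{sources} (a).
\end{proof}

\begin{lem}\label{constant}
The marked source is constant on every connected projective subscheme of $\widehat Y$.
\end{lem}

\begin{proof}
It suffices to treat a smooth projective curve $C$ with a global generator $e$ of $L$, and we may make finite base changes. By \ref{over-curves}, the moduli divisor of the source of the generic fiber has degree zero. By \cite[Theorem 3.3]{A2}, a klt-trivial fibration with effective horizontal boundary and numerically trivial moduli part becomes generically a product after a finite base change. So we may assume that the marked source of the generic fiber is $(S,\Delta,u\omega)$, where $(S,\Delta,\omega)$ is a marked pair over $\C$ and $u\in\C(C)^*$.

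For each $c\in C$, the form $\omega\otimes(dt/t)^r$ on $S\times C$ is tight at $c$. By \ref{over-curves}, so is $u\omega\otimes(dt/t)^r$. Hence $u$ has no zeros or poles, and it is constant. We can now compute $\src(c,e(c))$ on the plt pair $(S\times C,\Delta\times C+S\times\{c\})$. The result is $(S,\Delta,u\omega)$ for every $c$.
\end{proof}

\begin{lem}\label{closed}
Consider a Calabi--Yau family over a projective scheme $Y$.
\begin{itemize}
\item[(1)] The source is constant on every irreducible closed subset on which $L$ is numerically trivial.
\item[(2)] For every class $\xi$, the set $Y_\xi=\{y\mid\src(y)=\xi\}$ is Zariski closed, and $L$ is numerically trivial on it.
\end{itemize}
\end{lem}

\begin{proof}
In (1), $L$ is torsion on the normalization by \ref{normal}, so it has a generator on a finite cover. Then Lemma \ref{constant} applies.

For (2), let $W$ be an irreducible component of the closure of $Y_\xi$. By (1), it is enough to show that $L|_W\equiv0$. We replace $W$ with a smooth alteration. Then we may assume that, over a dense open set $W^\circ$, the marked sources form a family $(S_w,\Delta_w,\omega_w)$, of relative dimension $d$ say. We may also assume that the covers obtained by taking $r$-th roots of $\omega_w$ have $\mu_r$-equivariant resolutions $\widetilde S_w$ which form a smooth projective family. The form $\Omega_w=\omega_w^{1/r}$ is holomorphic, and it spans the eigenspace of $H^{d,0}(\widetilde S_w)$ for the tautological character $\chi$.

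For a smooth projective $d$-fold, possibly disconnected, let $T$ be the smallest saturated sub-Hodge structure of $H^d(\,\cdot\,,\mathbb Z)/\text{torsion}$ whose complexification contains $H^{d,0}$. With its intersection form, $T$ is a birational invariant, because pull-back under a birational morphism is a split isometric embedding. Moreover $T$ is primitive for every polarization, because $H^{d,0}$ is.

Fix a point $0\in W^\circ$ with source $\xi$, and let $T_0$ be the lattice of $\widetilde S_0$. Let $P_w$ be the primitive lattice in $H^d(\widetilde S_w)$. If $\src(w)=\xi$, then $\widetilde S_w$ is equivariantly birational to $\widetilde S_0$. This gives an isometric embedding of Hodge structures $\iota_w:T_0\to P_w$ with $\iota_w(\Omega_0)\in\C\Omega_w$. The $\iota_w$ are integral Hodge classes in $\operatorname{Hom}(T_0,P_w)$, all of the same norm.

By \cite[Theorem 1.1]{CDK}, the integral Hodge classes of bounded norm in a polarized variation form an algebraic variety which is finite over the base. The points $w$ with source $\xi$ are Zariski dense. So some irreducible component of this variety contains one of the $\iota_w$ and dominates $W^\circ$. On this component, $\iota(\Omega_0)$ is a non-zero flat section of type $(d,0)$ in the $\chi$-eigenspace. Hence, on a finite cover, the line bundle $\C\Omega_w$ is generated by a flat section.

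Let $C\subset W$ be a general complete intersection curve. After a finite base change, the moduli divisor of the family $(S_w,\Delta_w)$ over $C$ is the canonical extension of this line bundle \cite[Lemma 5.2]{A1}. So it has degree zero, and $L\cdot C=0$ by \ref{over-curves}. Since $L|_W$ is semi-ample, we get $L|_W\equiv0$.
\end{proof}

\section{Canonical periods}

For a mixed Hodge structure $H$ with Deligne splitting $H_\C=\bigoplus I^{p,q}$, we put $I^0H=\bigoplus_qI^{0,q}$. This is an exact functor, and $I^0H\simeq\Gr^0_FH_\C$. We recall two facts from \cite{De}. First, $I^0H^i_c(V)=0$ for $i>\dim V$. Second, if $V$ is smooth of dimension $n$, then the Poincar\'e pairing makes $I^0H^n_c(V)$ dual to $F^nH^n(V)$, which is the space of logarithmic $n$-forms on $V$.

\begin{say}[Periods]\label{periods}
Consider a Calabi--Yau family of relative dimension $n$ over a scheme $Y$, together with a generator of $L$. Then $\theta$ is a generator of $\omega_{U/Y}^{\otimes r}$. Let $\widetilde U\to U$ be the \'etale $\mu_r$-cover of its $r$-th roots, and let $\tilde f:\widetilde U\to Y$ be the projection. The sheaf $\omega_{\widetilde U/Y}$ has a tautological generator $\Omega$, on which $\mu_r$ acts by a character $\chi$. We put
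$$
\cH=(R^n\tilde f_!\C)_{\chi^{-1}},\qquad\text{so that}\qquad\cH_y=H^n_c(\widetilde U_y,\C)_{\chi^{-1}}.
$$
This sheaf is algebraically constructible and commutes with base change.

The relative dualizing sheaf has a trace $R^nf_*\omega_{X/Y}\to\cO_Y$ which is compatible with base change \cite{Kl}. We define a $\C$-linear map of sheaves
$$
\per:\cH\xrightarrow{\ \Omega\ }R^n\tilde f_!\,\omega^{\an}_{\widetilde U/Y}\longrightarrow R^nf_*\,\omega^{\an}_{X/Y}\longrightarrow\cO_Y^{\an}.
$$
The middle arrow is the trace of $\widetilde U\to U$ followed by extension by zero. The map $\per$ commutes with base change. If $\gamma\in\cH_y$ comes from the smooth locus of $\widetilde U_y$, then the value of the germ $\per(\gamma)$ at $y$ is $\int\gamma\wedge\Omega_y$, up to a universal non-zero constant.
\end{say}

\begin{lem}\label{line}
The space $I^0\cH_y$ is a line. It contains a unique element $\gamma_y$ such that $\per(\gamma_y)(y)=1$.
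\end{lem}

\begin{proof}
Put $V=\widetilde U_y$, and let $V^\circ$ be its smooth locus. We first determine $F^nH^n(V^\circ)_\chi$. The form $\Omega_y$ is logarithmic because $(X_y,B_y)$ is slc. Any logarithmic $\chi$-eigenform can be written $h\Omega_y$, where $h$ is a regular function on the smooth locus of $U_y$. Let $E$ be a prime divisor on the normalization of $X_y$ which lies outside this locus. Its coefficient $b$ in the boundary satisfies $0<b\leq1$. Since $h^r\theta$ has a pole of order at most $r$ along $E$, we have
$$
\operatorname{ord}_Eh\geq b-1>-1.
$$
Hence $h$ is regular on the normalization, and so it is constant on each irreducible component of $X_y$.

Let $D\subset V$ be the locus of double normal crossing points. In the complex
$$
I^0H^{n-1}_c(D)\longrightarrow I^0H^n_c(V^\circ)\longrightarrow I^0H^n_c(V),
$$
the second map is surjective because $\dim(V\setminus V^\circ)<n$. The dual of the first map sends a logarithmic form to the sum of its residues along the two branches at $D$. Now $\Omega_y$ generates $\omega_V$, so its two residues are opposite and non-zero. Therefore $h\Omega_y$ is in the kernel only if $h$ takes the same value on any two components of $X_y$ which meet in codimension one. Since $X_y$ is connected and $S_2$, such an $h$ is constant. This shows that $\dim I^0\cH_y\leq1$.

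Finally, some element of $I^0H^n_c(V^\circ)_{\chi^{-1}}$ pairs non-trivially with $\Omega_y$. The period of its image in $I^0\cH_y$ does not vanish at $y$.
\end{proof}

We call $\gamma_y$ the \emph{canonical cycle}. In general it is not flat in $y$. The next lemma shows that it is flat along complete curves on which $L$ is trivialized, including at degenerate fibers.

\begin{lem}\label{flat}
In \ref{periods}, assume that $Y=C$ is a smooth projective curve. Then $c\mapsto\gamma_c$ is a global section of $\cH$.
\end{lem}

\begin{proof}
Continuity can be checked after a finite base change. So we may assume that a component $X_1$ of the normalization of $X$ has connected fibers over $C$. Let $V\subset\widetilde U$ be the open set of points over $X_1$ at which $\tilde f$ is smooth. Then $V\to C$ is smooth and surjective. Fix $c\in C$ and consider the Gysin sequence
$$
H^{n+1}(V\setminus V_c)\xrightarrow{\ \mathrm{Res}\ }H^n(V_c)(-1)\longrightarrow H^{n+2}(V).
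$$
Let $\alpha\in F^{n+1}H^{n+1}(V\setminus V_c)_\chi$. By the first paragraph of the proof of Lemma \ref{line}, applied to general fibers, we have $\alpha=\Omega\wedge\tilde f^*\eta$ for a rational $1$-form $\eta$ on $C$. Since $V\to C$ is smooth and surjective, $\eta$ is regular away from $c$ and has at most a simple pole at $c$. By the residue theorem, it is regular at $c$ as well. Thus $\mathrm{Res}(\alpha)=0$.

By strictness, the Gysin map is injective on $F^nH^n(V_c)_\chi$. Dually, the restriction
$$
I^0H^n_c(V)_{\chi^{-1}}\longrightarrow I^0H^n_c(V_c)_{\chi^{-1}}
$$
is surjective. Choose a class on $V$ whose restriction pairs non-trivially with $\Omega_c$, and let $\Gamma\in I^0H^n_c(\widetilde U)_{\chi^{-1}}$ be its extension by zero. The restrictions $\Gamma_t$ to the fibers form a global section of $\cH$, and $\Gamma_t\in I^0\cH_t$ for every $t$. The period of this section is a holomorphic function on $C$ which does not vanish at $c$. So it is a non-zero constant, which we may take to be $1$. Then $\Gamma_t=\gamma_t$ for all $t$.
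\end{proof}

\begin{lem}\label{limit}
Consider two families as in \ref{periods} over a smooth curve $C$, and an isomorphism between them over $C\setminus\{c\}$ which preserves the forms $\theta$. Extend their canonical cycles at $c$ to local sections $\gamma^1$ and $\gamma^2$ of the respective sheaves $\cH$. Then $\gamma^1=\gamma^2$ on a punctured neighborhood of $c$.
\end{lem}

\begin{proof}
Fix a local parameter at $c$, and let $H_{\lim}$ be the limit mixed Hodge structure on $H^n_c(\widetilde U_t)$. It only depends on the family over $C\setminus\{c\}$. For each of the two families, the specialization map $H^n_c(\widetilde U_c)\to H_{\lim}$ is a $\mu_r$-equivariant morphism of mixed Hodge structures. This follows by applying the nearby cycle functor to the complex of mixed Hodge modules $\tilde f_!\Q$ (see \cite{Sa1} and \cite{Sa2}).

On each eigenspace, $\Gr_F^0H_{\lim}$ has the same dimension as for a general fiber. So $(I^0H_{\lim})_{\chi^{-1}}$ is a line by Lemma \ref{line}, and it contains both $\gamma^1$ and $\gamma^2$. Their periods both tend to $1$ at $c$. Hence they are equal.
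\end{proof}

\begin{prop}\label{germs}
Let a Calabi--Yau family over a scheme $Y$ be given. To every $\hat y=(y,e)\in\widehat Y$, one can attach a germ $\sigma_{\hat y}\in(L^{-1})^{\an}_y$ with $\sigma_{\hat y}(e)=1$ such that the following hold.
\begin{itemize}
\item[(1)] The germs commute with base change.
\item[(2)] Let $\widetilde F\subset\widehat Y$ be a projective subscheme and let $\hat y\in\widetilde F$. For all $\hat y'=(y',e')\in\widetilde F$ near $\hat y$, the germ at $y'$ of a representative of $\sigma_{\hat y}$ is $\sigma_{\hat y'}$.
\item[(3)] Suppose that two families over $Y$ with the same Hodge line bundle $L$ are isomorphic over a schematically dense open set $Y^\circ$, by an isomorphism which is the identity on $L$. Then they define the same germs at every point of $\widehat Y$.
\end{itemize}
\end{prop}

\begin{proof}
On $\widehat Y$, the bundle $L$ has a tautological generator, so \ref{periods} applies. Put $P=\per(\gamma_{\hat y})\in\cO^{\an}_{\widehat Y,\hat y}$. Write $\widehat Y=Y\times\C^*$ locally, with fiber coordinate $t$ and $\hat y=(y,1)$. After the \'etale base change $t=s^r$, the cover $\widetilde U$ becomes a product with $\C^*$, and $\Omega=s\cdot\Omega|_{s=1}$. Hence $P^r=t\cdot(P|_{t=1})^r$. So $P^r$ is a germ of a section of $L^{-1}$, and we take it as $\sigma_{\hat y}$. Property (1) is clear.

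For (2), extend $\gamma_{\hat y}$ to a local section $\gamma$ of $\cH$. A morphism from a smooth curve to $\widetilde F$ extends to the completion of the curve. So, by Lemma \ref{flat}, the canonical cycles form a section along every such curve. Lemma \ref{curves}, applied to $\hat y'\mapsto\gamma_{\hat y'}-\gamma(\hat y')$, shows that $\gamma_{\hat y'}=\gamma(\hat y')$ for $\hat y'\in\widetilde F$ near $\hat y$. Applying $\per$, we get (2).

For (3), extend the two canonical cycles at $\hat y$ to local sections. By Lemmas \ref{limit} and \ref{curves}, these agree at all points over $Y^\circ$ near $\hat y$. So the difference of their periods is a local section of $\cO^{\an}_{\widehat Y}$ which vanishes over $Y^\circ$. It is zero because $Y^\circ$ is schematically dense.
\end{proof}

\section{A criterion for semi-ampleness}\label{sec-criterion}

Let $L$ be a line bundle on a projective scheme. We say that two points lie in the same \emph{$L$-class} if they are equal or are joined by a connected chain of curves of $L$-degree zero. A subset is \emph{saturated} if it is a union of $L$-classes.

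\begin{prop}[{cf.~\cite[Theorem 1.4]{HLS}}]\label{criterion}
Let $L$ be a line bundle on a projective scheme $Y$. Assume that
\begin{itemize}
\item[(1)] $L$ is semi-ample on the normalization of $Y$;
\item[(2)] every $L$-class is Zariski closed;
\item[(3)] every $L$-class has an open neighborhood in $Y^{\an}$ on which a positive power of $L$ is trivial.
\end{itemize}
Then $L$ is semi-ample.
\end{prop}

\begin{proof}
The assumptions pass to closed subschemes with saturated support; for (1), we use norms. By noetherian induction, we may assume that $L$ is semi-ample on every closed subscheme whose support is saturated and different from $Y$. We replace $L$ with a power whenever it is convenient. Let $\nu:Y^\nu\to Y$ be the normalization. Write $\nu^*L=p^*A$, where $p:Y^\nu\to T$ satisfies $p_*\cO_{Y^\nu}=\cO_T$ and $A$ is very ample.

\smallskip
\noindent\emph{Step 1. A generic topological quotient.}
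Let $E_1\subset T\times T$ be the image of $Y^\nu\times_YY^\nu$. It is finite over both factors, because $L$ is numerically trivial on $\nu^{-1}\nu(p^{-1}(t))$ for every $t$. Let $E_j$ be its $j$-fold composite. Then $E=\bigcup_jE_j$ is an equivalence relation whose classes correspond to the $L$-classes. They are countable, and they are closed by (2), so they are finite.

The constructible sets $\{t\mid E_j(t)=E_{j+1}(t)\}$ therefore increase and cover $T$. Since $\C$ is uncountable, one of them is $T$. Hence $E=E_j$ for some $j$. In particular, $E$ is closed, and so is the saturation of any closed set.

Put $q=\dim T$. After removing a saturated closed subset of dimension less than $q$, we obtain a finite \'etale equivalence relation on a smooth scheme of pure dimension $q$. Let $Q$ be a connected component of the quotient, and let $T^\circ\subset T$ and $Y^\circ\subset Y$ be the corresponding saturated open sets. Then $T^\circ\to Q$ is finite \'etale. We also get a continuous proper map $g:Y^\circ\to Q$ whose fibers are $L$-classes. We will shrink $Q$ freely.

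\smallskip
\noindent\emph{Step 2. An analytic quotient near one fiber.}
By (3) and Step 1, we may assume that $L$ is trivial on finitely many saturated analytic open sets covering $Y$. Let $h_{\alpha\beta}$ be the transition functions. Let $Y_1$ be a resolution of a component of $Y^\nu$ lying over $Q$. The class $c_1(L)^q\in H^q(Y_1,\Omega^q_{Y_1})$ is not zero. Up to a constant, it is represented by the \v Cech cocycle
$$
d\log h_{\alpha_0\alpha_1}\wedge\dots\wedge d\log h_{\alpha_{q-1}\alpha_q}.
$$
So one of these forms is non-zero at some point over $Y^\circ$. The corresponding $q$ functions are constant on $L$-classes. They descend to holomorphic functions on an open set of $Q$, which are coordinates on some ball $V\subset Q$. Thus they make $g:\cU=g^{-1}(V)\to V$ a proper morphism of complex spaces. After passing to a smaller ball, we may assume that it is flat. Note that $L|_{\cU}$ is trivial.

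\smallskip
\noindent\emph{Step 3. Algebraization.}
We claim that, after shrinking $Q$, a power of $L$ has an algebraic generator on $Y^\circ$, and that for every $\psi\in\cO(Q)$ there is a regular function $\tilde\psi$ on $Y^\circ$ whose values are $\psi\circ g$.

The family $\cU\to V$ defines a holomorphic map $V\to\operatorname{Hilb}(Y)$. It is an immersion because $\cU\to Y$ is an open embedding. Let $H$ be the Zariski closure of its image. By constructibility, there is a smooth dense open set $H^\circ\subset H$ over which the universal subscheme has connected fibers and carries a generator of $L$. Choose $v\in V$ mapping to $H^\circ$. Choose a smooth $q$-dimensional locally closed subvariety $V'\subset H^\circ$ through this point with the same tangent space as $V$. Let $\cU'\to V'$ be the universal subscheme, and let $\varepsilon:\cU'\to Y$ be the evaluation map.

The first order neighborhoods of $v$ in $V$ and in $V'$ coincide. So, at a point of the fiber over $v$, the map $\varepsilon$ induces a homomorphism $R\to R'$ of complete local rings with $R/I^2\simeq R'/I'^2$, where $I$ and $I'$ are the ideals of the fiber. By flatness, $\operatorname{gr}_IR$ and $\operatorname{gr}_{I'}R'$ are polynomial rings in $q$ variables over $R/I=R'/I'$. The map between them is bijective in degrees $0$ and $1$, so $R\simeq R'$. Thus, after shrinking $V'$, the map $\varepsilon$ is \'etale with image in $Y^\circ$.

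Each fiber $\cU'_s$ lies in one $L$-class. This defines a map $\tau:V'\to Q$ with constructible graph. It is dominant, because the image of $\varepsilon$ is a neighborhood of $g^{-1}(v)$. After shrinking $Q$ and $V'$, it is a finite \'etale morphism, of degree $d$ say. Then $\cU'_s$ is open and closed in the preimage of the class $g^{-1}(\tau(s))$. Since $\varepsilon$ is \'etale and this class is connected, $\cU'_s$ maps bijectively onto it. So every fiber of $\varepsilon:\cU'\to Y^\circ$ has $d$ points, and $\varepsilon$ is finite \'etale.

The norm of a generator of $\varepsilon^*L$ is a generator of $L^d$, and we can take $\tilde\psi=\frac1d\operatorname{Tr}_\varepsilon(\tau^*\psi)$. This proves the claim. From now on, $e$ denotes a generator of $L$ on $Y^\circ$. It induces a generator of $A$ on $T^\circ$.

\smallskip
\noindent\emph{Step 4. Sections on a finite modification.}
Let $\delta$ be the degree of $T^\circ\to Q$. For $a\in H^0(T,A)$, let $\psi_a\in\cO(Q)$ be the norm of $a/e$, and put $u_a=\tilde\psi_ae^\delta\in H^0(Y^\circ,L^\delta)$.

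Fix continuous metrics on $L$ and on $A$. The two induced metrics on $\nu^*L$ are comparable. So $|e(t)|/|e(t')|$ is bounded for $(t,t')\in E_1$ with $t\in T^\circ$, and hence also for $(t,t')\in E=E_j$. Therefore, on $T^\circ$, the ratio of $|u_a(t)|$ to
$$
\prod_{t'\in E(t)}|a(t')|
$$
lies between two positive constants. It follows that $u_a$ extends to the closure of $T^\circ$, which is normal. Since $E$ is closed, the extension does not vanish at a point $t_0$ if $a$ has no zeros on the finite set $E(t_0)$. By Lemma \ref{adjoin}, we get a finite morphism $\pi:Y'\to Y$, which is an isomorphism over $Y^\circ$, such that $\pi^*L$ is semi-ample.

\smallskip
\noindent\emph{Step 5. Descent.}
Write $\pi^*L=p'^*A'$, where $p':Y'\to T'$ satisfies $p'_*\cO_{Y'}=\cO_{T'}$ and $A'$ is ample. The set $W=Y\setminus Y^\circ$ is saturated. So $\pi^{-1}(W)$ is the preimage of a closed subset of $T'$. Let $\mathfrak a$ be the ideal of this subset, and let $W'_b\subset Y'$ be the subscheme defined by $\mathfrak a^b\cO_{Y'}$.

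The kernel and cokernel of $\cO_Y\to\pi_*\cO_{Y'}$ are supported on $W$. By the Artin--Rees lemma, there is an ideal $J\subset\cO_Y$ with zero set $W$ which maps isomorphically onto an ideal $J'$ of $\pi_*\cO_{Y'}$. Then a section of $L^k$ on $Y$ is the same as a pair of sections, on $Y'$ and on $V(J)$, which agree on $V(J')$.

Choose $b$ with $V(J')\subset W'_b$. By the theorem on formal functions in its Mittag-Leffler form, there is $c\geq b$ such that $p'_*\cO_{W'_c}$ and $\cO_{T'}$ have the same image in $p'_*\cO_{W'_b}$. Choose a subscheme $W_1\supset V(J)$ supported on $W$ with $\pi^{-1}(W_1)\supset W'_c$. Let $u\in H^0(W_1,L^k)$ with $k\gg0$. By Serre vanishing on $T'$, the pull-back of $u$ to $W'_b$ extends to $Y'$. Hence $u|_{V(J)}$ extends to $Y$. By induction, $L|_{W_1}$ is semi-ample, so the stable base locus of $L$ does not meet $W$.

Finally, the sections of $\mathfrak a^b\otimes A'^k$ glue with zero on $V(J)$. For $k\gg0$, they have no common zeros on $Y^\circ$. Therefore $L$ is semi-ample.
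\end{proof}

\section{Proof of Theorem \ref{main}}

We first compactify families locally. For this we use Birkar's moduli spaces; see \cite{KX} for an earlier result on their irreducible components.

\begin{thm}[{\cite[Theorem 1.14]{Bi} and its proof}]\label{birkar}
Fix $n$, $r$, and $v$. Consider, over reduced schemes, the projective families $(X,B),A$ of connected $n$-dimensional slc pairs with $K_{X_s}+B_s\sim_\Q0$ such that $rB$ and $rA$ are effective relative Mumford divisors, $A_s$ is ample of volume $v$, and $(X,B+tA)$ is locally stable for all small $t\geq0$. They are parametrized by a reduced proper Deligne--Mumford quotient stack $\mathcal M$ with projective coarse moduli space.
\end{thm}

After we replace $r$ with a multiple, the universal family over $\mathcal M$ is a Calabi--Yau family. Indeed, we may assume that $r(K_{X/\mathcal M}+B)$ is Cartier and trivial on the generic fibers. By semicontinuity, it has a non-zero section on every fiber, so it is trivial on every fiber. By Grauert's theorem, it comes from $\mathcal M$.

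\begin{lem}\label{compactify}
Let a Calabi--Yau family over a scheme $Y$ be given, and let $y\in Y$. After replacing $r$ with a multiple, there are an affine scheme $S$, a flat morphism $S\to Y$ whose image contains $y$, and a morphism $S\to Z$ to a projective scheme, such that the family over $S$ is the pull-back of a Calabi--Yau family over $Z$.
\end{lem}

\begin{proof}
We may assume that $Y$ is affine. Let $A$ be a general relatively very ample Cartier divisor on $X$. It contains no slc stratum of $(X_y,B_y)$. So, after shrinking $Y$, it defines a morphism $Y_{\red}\to\mathcal M$ by \ref{loc-stable}. By \cite[Theorem 1]{KV}, there is a finite flat surjective local complete intersection morphism $Z_0\to\mathcal M$ from a projective scheme. Let $S_0$ be a small affine open subset of $Y_{\red}\times_{\mathcal M}Z_0$ which contains a point over $y$. By lifting its equations, we get an affine scheme $S$, flat over $Y$, with $S\times_YY_{\red}=S_0$ \cite[Tag 00T0]{St}.

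The morphism $a:S_0\to Z_0$ is affine. Hence the sheaf
$$
\cO_{Z_0}\times_{a_*\cO_{S_0}}a_*\cO_S
$$
defines a scheme $Z_\infty$, the pushout of $Z_0$ and $S$ along $S_0$. It is a nilpotent thickening of $Z_0$, in general not of finite type. The total spaces of the families over $Z_0$ and $S$ glue to a flat finitely presented scheme $X_\infty$ over $Z_\infty$ \cite[Tags 07RT and 07RX]{St}. Line bundles and their isomorphisms glue in the same way. We glue the Hodge line bundles, the isomorphisms $\theta$, and a Cartier multiple of $A$. An ample line bundle on $Z_0$ also extends to $Z_\infty$, because its pull-back to the affine scheme $S_0$ lifts to $S$.

By noetherian approximation, all these data descend along an affine morphism $Z_\infty\to Z$, where $Z$ is of finite type and $Z_0\to Z$ is a closed immersion. We replace $Z$ with the schematic image of $Z_\infty$. Then $Z$ is a nilpotent thickening of $Z_0$ with an ample line bundle, so it is projective. Likewise, the descended family is projective over $Z$. Conditions (1) and (2) of Definition \ref{def-family} only involve $Z_{\red}=(Z_0)_{\red}$, so they hold.
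\end{proof}

The next proposition is the core of the proof. For $R=\emptyset$, it is the semi-ampleness of $L$ on an arbitrary projective scheme.

\begin{prop}\label{invariant}
Let a Calabi--Yau family over a projective scheme $Z$ be given. Let $p_1,p_2:R\to Z$ be morphisms from a quasi-projective scheme. Fix an isomorphism between the two induced families over $R$, and let $\alpha:p_1^*L\to p_2^*L$ be the resulting isomorphism. Then some power $L^k$ is generated by sections $u$ with $\alpha(p_1^*u)=p_2^*u$.
\end{prop}

\begin{proof}
Choose a projective scheme $\overline R$ which contains $R$ as a schematically dense open set and to which $p_1$ and $p_2$ extend. By Lemma \ref{two-ext}, $\alpha$ extends to an isomorphism on the normalization of $\overline R$. By Lemma \ref{adjoin}, we may assume that it extends to an isomorphism on $\overline R$.

Take very ample line bundles $H$ on $Z$ and $G$ on $\overline R$. Choose closed embeddings $j_1,j_2:\overline R\to\PP^m$ with disjoint images such that
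$$
j_1^*\cO(1)\simeq G\otimes p_2^*H\quad\text{and}\quad j_2^*\cO(1)\simeq G\otimes p_1^*H.
$$
Put $Y'=Z\times\PP^m$. The maps $(p_1,j_1)$ and $(p_2,j_2)$ embed two disjoint copies of $\overline R$ in $Y'$. Let $\rho:Y'\to Y$ be the finite morphism which identifies them \cite[Th\'eor\`eme 5.4]{Fe}. Thus $\cO_Y\subset\rho_*\cO_{Y'}$ consists of the functions which agree on the two copies, and the same is true analytically. The ample bundle $H\boxtimes\cO(1)$ has isomorphic restrictions to the two copies. So it descends, and $Y$ is projective.

We use $\alpha$ to descend the Hodge line bundle of $Y'$ to a line bundle on $Y$, again denoted by $L$. The sections of $L^k$ on $Y$ are exactly the sections $u$ in the statement. It therefore suffices to verify the assumptions of Proposition \ref{criterion} for $Y$. Note that the family itself need not descend to $Y$, since the two families over $\overline R$ may differ over $\overline R\setminus R$.

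Assumption (1) follows from \ref{normal}. By Lemma \ref{two-ext}, the marked source descends from $\widehat Y'$ to a function on $\widehat Y$. By Lemma \ref{closed}, the $L$-classes of $Y$ are then the connected components of the closed sets $\rho(Y'_\xi)$. This gives assumption (2).

Let $F$ be an $L$-class. Fix a marking $\hat\xi$ of its source, and put
$$
\widetilde F=\{(y,e)\in\widehat Y\mid y\in F,\ \src(y,e)=\hat\xi\}.
$$
By \ref{sources} (b), every fiber of $\widetilde F\to F$ is an orbit of the same finite group $\mu_l\subset\C^*$. By \ref{normal}, $L$ has a generator $e$ on a connected finite cover of each irreducible component of $\rho^{-1}(F)$. By Lemma \ref{constant}, we can scale $e$ so that its marked source is $\hat\xi$ everywhere. The set $\widetilde F$ is the union of the images of the finitely many sections $\zeta e$ with $\zeta\in\mu_l$. Hence $\widetilde F$ is projective, and $\widetilde F\to F$ is a covering map of degree $l$.

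By Proposition \ref{germs} (1) and (3), the germs $\sigma$ at two identified points of $\widehat Y'$ have the same restriction to $\overline R$. So they descend to germs $\sigma_{\hat y}\in(L^{-1})^{\an}_y$ on $Y$. The preimage of $\widetilde F$ in $\widehat Y'$ is projective. Hence, by Proposition \ref{germs} (2), the germs
$$
\prod_{\hat y\in\widetilde F_y}\sigma_{\hat y}\in(L^{-l})^{\an}_y\qquad(y\in F)
$$
patch along $F$. Since $F$ is compact, they come from a section on a neighborhood of $F$ in $Y^{\an}$. This section has no zeros on $F$, which gives assumption (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Lemma \ref{compactify} to an atlas of $\cY$ and take a finite disjoint union. We obtain an affine scheme $S$, a flat surjective morphism $S\to\cY$, and a morphism $S\to Z$ to a projective scheme which induces the family over $S$. Let $R\to S\times_\cY S$ be an \'etale surjection from an affine scheme. The two morphisms $R\to Z$ induce isomorphic families. Proposition \ref{invariant} gives sections $u_0,\dots,u_N$ which generate $L^k$ on $Z$ and whose two pull-backs to $R$ agree. By faithfully flat descent, their pull-backs to $S$ descend to $\cY$. They generate $L^k$ there and define $\varphi$. Let $\varphi_Z:Z\to\PP^N$ be the morphism defined by the $u_i$.

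By Lemma \ref{closed}, the source is locally constant on the fibers of $\varphi_Z$, and each set $\varphi_Z(Z_\xi)$ is finite. Since $S\to\cY$ is open and surjective, this proves (1).

Let $V$ be as in (2). There is a normal alteration $V'\to V$ such that $V^\circ\to\cY$ lifts to a rational map $V'\dashrightarrow S$ and the induced map $V'\to Z$ is a morphism. The families over $V'$ coming from $V$ and from $Z$ are generically isomorphic. By Lemma \ref{two-ext}, their Hodge line bundles agree. So the sections defining $V^\circ\to\PP^N$ extend without common zeros on $V'$. As $V$ is normal, they do so on $V$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the universal property of $\pi$, the morphism $\varphi$ factors through $M$. Suppose that a fiber of $M\to\PP^N$ contains a curve. This curve is dominated by an irreducible curve mapping to a fiber of $\varphi$. Along the latter, the source is constant by Theorem \ref{main} (1), which contradicts the assumption. So $M\to\PP^N$ is quasi-finite and separated. By Zariski's main theorem, $M$ is a schematically dense open subscheme of a scheme $\overline M$ which is finite over $\PP^N$. The pull-back of $\cO(1)$ to $\overline M$ is ample.

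Let $V$ be as in Theorem \ref{main} (2). The closure of $V^\circ$ in $V\times_{\PP^N}\overline M$ is finite and birational over the normal variety $V$. Hence it is the graph of a morphism $V\to\overline M$.
\end{proof}

We finish with two comments on the limits of Theorem \ref{main}.

\begin{rem}\label{final}
(i) The finite ambiguity in Theorem \ref{main} (1) cannot be removed. Let $\cY$ be the moduli stack of principally polarized abelian surfaces. By (1), $\varphi$ is quasi-finite on the coarse space, so its fibers have bounded cardinality. On the other hand, the number of isomorphism classes of principal polarizations on $E\times E$ is unbounded as $E$ runs over the elliptic curves with complex multiplication \cite{Ha}. So $\varphi$ cannot identify all the points with the same source.

(ii) The same exponent $k$ works for all families induced from one stack of finite type, over arbitrary bases. The conjecture \cite[Conjecture 7.13.3]{PS} asks, over normal bases, for an exponent depending only on the dimension and the coefficients. Our argument gives no such bound for unbounded collections of fibers.
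\end{rem}

\end{document}
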